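\documentclass[a4paper,11pt]{article}
\usepackage{a4wide}
\usepackage{theorem}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[english]{babel}

\newtheorem{theo}{\indent Theorem \newline}[section]
\newtheorem{defi}[theo]{\indent Definition\newline}
\newtheorem{rem}[theo]{\noindent Remark}
\newtheorem{prop}[theo]{\indent Proposition\newline}
\newtheorem{lemma}[theo]{\indent Lemma\newline}
\newtheorem{cor}[theo]{\indent Corollary \newline}

\def\Z{{\mathbb{Z}}}
\def\R{{\mathbb{R}}}
\def\C{{\mathbb{C}}}
\def\D{{\cal D}}
\def\E{{\cal E}}
\def\Hs{{\cal H}}
\newcommand{\Hom}{\mathop{\rm Hom}\nolimits}
\newcommand{\End}{\mathop{\rm End}\nolimits}
\newcommand{\Tor}{\mathop{\rm Tor}\nolimits}

\begin{document}

\title{Floer obstructions, wreath products and Lagrangian connected sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begingroup
\renewcommand{\thefootnote}{}
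\footnotetext{Keywords: Lagrangian embeddings, Floer cohomology, connected sums, local systems.}
\footnotetext{AMS Classification: 53D12, 53D40.}
\endgroup

{\bf Abstract:}

We prove that the connected sum of two three-tori has no Lagrangian embedding in $\C^3$. The same holds for $T^3 \# Y$ whenever $Y$ is a closed orientable aspherical three-manifold which is hyperbolic or has positive first Betti number, and for $T^n \# T^n$ in $\C^n$ for every odd $n \geq 3$. No monotonicity is assumed, so that Floer theory may be obstructed. We show that the obstruction is governed by one element of the group algebra, carried by the sphere of the connected sum, and we kill this element with local systems of infinite rank built from a wreath product.

\section*{Introduction}

This paper is concerned with the topology of closed Lagrangian submanifolds of $\C^n$, and with the obstruction to Floer theory pointed out by Kontsevich \cite{Kont} and studied in \cite{FOOO}. Welschinger \cite{Wels} overcame this obstruction for Lagrangian spheres in manifolds $X$ with vanishing first Chern class, by making the holomorphic disks disappear. He deduced that these spheres cannot be displaced, so that $X \times \C^m$, $m \geq 1$, contains none. For other Lagrangian submanifolds the disks cannot be removed in general, and even in $\C^3$ it is not known which manifolds occur.

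Fukaya \cite{Fuk} and Irie \cite{Irie} proved that a prime orientable Lagrangian submanifold of $\C^3$ is the product of a circle with a surface. Evans and K\c{e}dra \cite{EK} reached the same conclusion for monotone orientable ones. In the opposite direction, Ekholm, Eliashberg, Murphy and Smith \cite{EEMS} embedded $Y \# (S^1 \times S^2)$ for every closed orientable $Y$. Whether a connected sum of aspherical three-manifolds can be embedded is Problem 11.1 of \cite{Fuk}, Question 2.1 of \cite{Smith} and Question 5 of \cite{EK}. Li \cite{Li2} recently excluded connected sums of aspherical spin manifolds in all even dimensions, and the odd-dimensional problem remained open.

We answer the question negatively for $T^3 \# Y$, where $Y$ is any closed orientable aspherical three-manifold which is hyperbolic or has positive first Betti number, and in particular for $T^3 \# T^3$. In every odd dimension we exclude $T^n \# Y$ when $Y$ is spin, aspherical and has virtually polycyclic fundamental group, see Theorem \ref{theomain}. We do not solve the whole problem: our argument needs one summand to be a torus, and allows only one further summand which is not a rational homology sphere.

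Following Damian \cite{Dam} and Li \cite{Li1}, \cite{Li2}, we use Floer theory with coefficients in the group algebra of $L$. For an aspherical manifold, this theory has no obstruction in positive degrees. For a connected sum, the sphere carries one, and we show that its leading term is an element $r$ of the group algebra. If $r$ were a unit, no local system could be unobstructed. We prove instead that $r$ is a sum of commutators, and we construct representations in which $r = 0$ is a transversally cut out equation. The idea of solving a noncommutative equation order by order over a division ring goes back to Makar-Limanov \cite{ML}. The disks of Maslov index two then still produce a curvature. We show that it vanishes by comparing two such representations, which have many extensions but no morphism between them. The Floer cohomology of this pair is defined and is not zero, a contradiction. The only analytic input is the theorem of Irie recalled as Theorem \ref{theoirie}.

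The first part sets up Floer theory with coefficients in an algebra. The second one studies the obstruction carried by the sphere. The third one, purely algebraic, constructs the representations, and the last one contains the theorem.

\tableofcontents

\section{Floer theory with coefficients in an algebra}

Throughout, $n \geq 3$ is odd and $L$ is a closed connected oriented spin Lagrangian submanifold of $\C^n$. Its area and Maslov classes are denoted by $\omega : H_1(L ; \Z) \to \R$ and $\mu : H_1(L ; \Z) \to 2\Z$. Algebras are unital, and they are over $\C$, as are unmarked tensor products and spaces of homomorphisms. If $V$ is a vector space, $V_\Lambda$ is the space of series $\sum T^{\nu_i} v_i$ with $\nu_i \to +\infty$. The subspaces $V_{\Lambda_0}$ and $V_{\Lambda_+}$ are defined by $\nu_i \geq 0$ and $\nu_i > 0$. Dots at the end of a series stand for terms of higher order.

\subsection{Systems of coefficients}

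\begin{defi}
A system of coefficients is a pair $(N , \rho)$, where $N$ is an algebra, of any dimension, and $\rho : \pi_1(L) \to N^\times$ is a homomorphism.
\end{defi}

The fundamental group acts on $N$ by conjugation. We denote by $\Omega(N)$ the complex of differential forms on $L$ with values in this local system which locally take values in a finite-dimensional subspace. It computes $H^*(L ; N)$.

Let us recall the result of \cite{Irie}. For $a \in H_1(L ; \Z)$ and $j \geq 0$, consider the smooth Moore loops of $L$ in the class $a$, with $j+1$ marked points. A de Rham chain of such loops is a finite sum of triples $(W , \varphi , \eta)$, modulo integration along the fibers of submersions. Here $W$ is an oriented manifold, $\varphi$ is a smooth family of marked loops parameterized by $W$ whose evaluation $ev_0$ at the zeroth point is a submersion, and $\eta$ is a compactly supported form on $W$. The dimension of the triple is $\dim W - \deg \eta$. Insertion of a loop at a marked point turns these chains into a differential graded operad, hence into a differential graded Lie algebra. Let $\widehat{C}$ be this Lie algebra, where one takes the product over $j$ and completes the sum over $a$ with respect to $\omega(a)$.

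\begin{theo}[Irie, Theorem 5.1 of \cite{Irie}]
\label{theoirie}
There exist $x, y, z \in \widehat{C}$ such that $\partial x = \frac{1}{2} [x,x]$ and $\partial y - [x,y] = z$, with the following properties.

1) The component $x(a,j)$ has dimension $n - 2 + j + \mu(a)$. It vanishes unless $\omega(a) > 0$, or $a = 0$ and $j \geq 2$.

2) The component $z(a,j)$ has dimension $n + j + \mu(a)$. It vanishes unless $\omega(a) > 0$ or $a = 0$.

3) The chains $x(0,2)$ and $z(0,0)$ are cycles, homologous up to sign to the fundamental cycle of constant loops.
\end{theo}

A triple $(W , \varphi , \eta)$ defines an operation
$$(\alpha_1 , \dots , \alpha_j) \in \Omega(N)^{\otimes j} \longmapsto \pm (ev_0)_! \big( \eta \wedge P_0 \, (ev_1^* \alpha_1) \, P_1 \cdots (ev_j^* \alpha_j) \, P_j \big) \in \Omega(N),$$
where $P_0 , \dots , P_j$ are the parallel transports of $\rho$ along the $j+1$ arcs of the loop. These transports are locally constant on $W$ and $\eta$ has compact support, so that the integral is a finite sum of scalar ones. Inserting a loop at a marked point amounts to composing the operations. We thus get a morphism of differential graded operads, which for $N = \C$ is the one of \cite{IrieBV}. Weighting the class $a$ by $T^{\omega(a)}$, the element $x$ and the de Rham differential become operations
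$$m_j = \sum_a T^{\omega(a)} m_{j,a} \, , \qquad \deg m_{j,a} = 2 - j - \mu(a), \qquad j \geq 0.$$
They form a gapped filtered $A_\infty$-algebra in the sense of \cite{FOOO}, graded modulo two. At order zero in $T$, $m_0$ vanishes, $m_1$ is the de Rham differential and $m_2$ induces the cup product, up to the usual signs.

Every odd element $b \in \Omega(N)_{\Lambda_+}$ defines deformed operations $m_j^b$. We call $m_0^b = \sum_j m_j(b , \dots , b)$ the curvature of $b$. It is even, its leading coefficient is closed, and
\begin{equation}
\label{eqsquare}
m_1^b m_1^b (\alpha) = \pm \big( m_2^b (m_0^b , \alpha) - m_2^b (\alpha , m_0^b) \big),
\end{equation}
where we normalize the sign of $m_2^b$ as for the cup product.

The formula for the operations shows three properties which we use constantly.

$F_1$: The operations commute with morphisms of systems of coefficients.

$F_2$: If $N$ is an algebra of block matrices and $\rho$ is block diagonal, the operations compose the blocks as a product of matrices does. If $b$ is block diagonal too, $m_1^b$ preserves each block.

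$F_3$: Multiplying $\rho$ by a character $\chi$ of $H_1(L ; \Z)$ does not change $\Omega(N)$ and multiplies $m_{j,a}$ by $\chi(a)$.

Let us apply $F_3$ to $\chi_\mu = (-1)^{\mu/2}$, multiplying at the same time the component of degree $p$ of $b$ by $(-1)^{(p-1)/2}$. From the degree of $m_{j,a}$, the component of degree $p$ of the curvature gets multiplied by $(-1)^{(p-2)/2}$. In particular, the component of degree zero changes sign.

\begin{prop}
\label{propdisplacement}
If $m_0^b = 0$, the complex $(\Omega(N)_\Lambda , m_1^b)$ is acyclic.
\end{prop}

{\bf Proof:}

The elements $y$ and $z$ act as Hochschild cochains, and $z$ is the coboundary of $y$. Evaluating this relation on $b$, we get $z^b = \pm m_1^b (y^b)$, where $y^b = \sum_j y_j(b , \dots , b) \in \Omega(N)_\Lambda$ and likewise for $z^b$. By Theorem \ref{theoirie}, $z^b = \pm 1 + \cdots$. The chain map $m_2^b(z^b , \cdot)$ is thus a quasi-isomorphism at order zero in $T$, hence a quasi-isomorphism, the complex being gapped and complete. Since $z^b$ is exact, this map also vanishes in cohomology. $\square$

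\subsection{Minimal models}
\label{subsectminimal}

A splitting of the complex $\Omega(N)$ transfers the operations to operations $\overline{m}_j$ on $H^*(L ; N)_{\Lambda_0}$, see \S 5.4 of \cite{FOOO}. At order zero, $\overline{m}_1$ vanishes and $\overline{m}_2$ is the cup product. We choose the splitting block by block, so that $F_2$ and $F_3$ persist.

Every $u \in H^1(L ; N)_{\Lambda_+}$ determines an odd element $b \in \Omega(N)_{\Lambda_+}$ and a map $i^u : H^*(L ; N)_{\Lambda_0} \to \Omega(N)_{\Lambda_0}$. This map reduces at order zero to a choice of representatives, and it sends $\overline{m}_0^u$ to $m_0^b$. Modulo any power of $T$ which divides the curvature, it is a homotopy equivalence of complexes from $\overline{m}_1^u$ to $m_1^b$.

\section{The obstruction carried by the sphere}

From now on, $L$ is diffeomorphic to $T^n \# Y \# Z$, where $Y$ is aspherical and $Z$ is a rational homology sphere, possibly $S^n$. Set $G_1 = \Z^n$, $G_2 = \pi_1(Y)$ and $\pi = G_1 * G_2$. All our systems of coefficients factor through the quotient $\pi$ of $\pi_1(L)$. Replacing $L$ by the graph of a small closed one-form, we assume that $\omega$ is injective on $H_1(L ; \Z)$ modulo torsion. We denote by $\Sigma$ the sphere which separates $T^n$ from $Y \# Z$, and put the base point on it.

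\subsection{The leading term}

Let $V$ be a $\C\pi$-module. The summand $Z$ does not contribute to $H^*(L ; V)$. Collapsing $\Sigma$, we get $H^p(L ; V) = H^p(\pi ; V)$ for $p \leq n-2$, and an exact sequence
\begin{equation}
\label{eqMV}
0 \to H^{n-1}(\pi ; V) \to H^{n-1}(L ; V) \stackrel{\int_\Sigma}{\longrightarrow} V \to V_{G_1} \oplus V_{G_2} \to H^n(L ; V) \to 0.
\end{equation}
Here $V_{G_i} = H^n(G_i ; V)$ is the space of coinvariants, onto which $V$ maps by projection up to sign, and $H^p(\pi ; V) = H^p(G_1 ; V) \oplus H^p(G_2 ; V)$ for $p \geq 2$.

\begin{defi}
The module $V$ is called regular if $H^p(G_i ; V) = 0$ for $p \geq 2$ and $i = 1,2$. A system of coefficients $(N , \rho)$ is regular if $N$ is.
\end{defi}

The cohomology $H^*(L ; V)$ of a regular module lies in degrees $0$, $1$ and $n-1$, and $\int_\Sigma$ identifies $H^{n-1}(L ; V)$ with $V$. If $\theta \in \Omega(N)$ is a closed even form, we denote by $\theta^0 \in N$ its component of degree zero and by $\theta^\Sigma \in N$ its integral over $\Sigma$.

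\begin{prop}
\label{propr}
There exist $\lambda > 0$ and a non-zero element $r \in \C\pi$, supported on elements of area $\lambda$, with the following property. Let $(N , \rho)$ be a system of coefficients, and let $b \in \Omega(N)_{\Lambda_+}$ be odd with curvature $T^\nu \theta + \cdots$, where $\nu \leq \lambda$ and $\theta$ may vanish. Then $\theta^0 = 0$. Moreover, $\theta^\Sigma = 0$ if $\nu < \lambda$ and $\theta^\Sigma = \rho(r)$ if $\nu = \lambda$.
\end{prop}

{\bf Proof:}

Let $R = \C\pi$ be the free module of rank one and $M$ be any module. Then $\Hom(R , M)$ is coinduced, so that it is regular and has no cohomology on $L$ in odd degrees. Let $b_R$ and $b$ be odd elements with coefficients in $\End R$ and $\End M$, with curvatures $T^\nu \theta_R + \cdots$ and $T^\nu \theta + \cdots$. We claim that every $\pi$-linear map $f : R \to M$ satisfies
\begin{equation}
\label{eqcompare}
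\theta^0 f = f \theta_R^0 \quad \text{and} \quad \theta^\Sigma f = f \theta_R^\Sigma .
\end{equation}
Indeed, consider the block $\Hom(R , M)$ of $\End(R \oplus M)$. Its operator $m_1$ squares to zero modulo $T^\nu$. Since there is no odd cohomology, $f$ extends order by order to an even element $\tilde{f}$ such that $m_1 \tilde{f} = T^\nu w + \cdots$. The coefficient of $T^\nu$ in (\ref{eqsquare}) shows that $m_2(\theta , f) - m_2(f , \theta_R)$ is exact at order zero, hence the claim.

Taking $M = R$ and $b = b_R$, we see that $\theta_R^0$ and $\theta_R^\Sigma$ commute with right multiplications. They are thus left multiplications by elements $c_\nu$ and $r_\nu$ of $\C\pi$. Since $f(1)$ is arbitrary, (\ref{eqcompare}) now says that on any module, $\theta^0$ and $\theta^\Sigma$ are the actions of $c_\nu$ and $r_\nu$.

The map $\theta_R^0$ is $\pi$-linear, so that $c_\nu$ lies in the center of $\C\pi$, which is $\C$. On the module $R$ twisted by $\chi_\mu$, we have found an element whose curvature has $\theta^0 = -c_\nu$. Hence $c_\nu = 0$. On the module $R$ twisted by $e^{\omega}$, the element obtained from $b_R$ by substituting $e^\tau T^\tau$ for each $T^\tau$ has $\theta^\Sigma = e^\nu r_\nu$. This has to be the twisted action of $r_\nu$, so that $r_\nu$ is supported on elements of area $\nu$.

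We now construct $b_R$ order by order, starting from $0$. If $r_\nu = 0$, then $\theta_R$ is exact by regularity, and we correct $b_R$ by a primitive. If this never stopped, we would get $b_R$ without curvature. The complex $(\Omega(\End R)_\Lambda , m_1^{b_R})$ would not be acyclic, since $H^*(L ; \End R)$ is non-zero and even. This contradicts Proposition \ref{propdisplacement}. The construction therefore stops at some order $\lambda$, with $r = r_\lambda \neq 0$. The statement for $(N , \rho)$ follows by letting $N$ act on $M = N$ by left multiplication. $\square$\\

By our choice of $\omega$, all the elements in the support of $r$ have the same rational homology class.

\subsection{Commutators}

For a bimodule $V$ over a group $G$, let $[G , V]$ be the span of the elements $gv - vg$. The coinvariants of the action by conjugation are $V / [G , V]$.

\begin{lemma}
\label{lemmakill}
Let $A$ be an algebra containing $\C G$ and projective as a right $\C G$-module. Every class of $H^p(G ; A)$, $p \geq 2$, vanishes in some larger algebra $A'$ with the same property.
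\end{lemma}

{\bf Proof:}

Let $J_p$ be the $p$-th syzygy in a resolution of $\C G$ by free bimodules, so that $0 \to J_p \to P \to J_{p-1} \to 0$ is exact with $P$ free. The class is represented by a bimodule map $J_p \to A$. The sequence stays exact after tensoring with $A$ over $\C G$ on both sides, because $\Tor_p^{\C G}(A , A) = 0$. Pushing it out, we get an exact sequence of $A$-bimodules
$$0 \to A \to B \to Q \to 0, \qquad Q = A \otimes_{\C G} J_{p-1} \otimes_{\C G} A,$$
such that the class vanishes in $B$. The right module $A \otimes_{\C G} J_{p-1}$ is a syzygy of the projective module $A$. It is thus projective, and $Q$ is a projective right $A$-module.

Let $A'$ be the quotient of the tensor algebra of $B$ over $A$ which identifies $1 \in A \subset B$ with the unit. As $Q$ is flat, the filtration of $A'$ by length has successive quotients $A$, $Q$, $Q \otimes_A Q$ and so on. So $A'$ contains $A$, is projective over it, and receives $B$. $\square$

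\begin{prop}
\label{propcommutator}
The element $r$ belongs to $[G_1 , \C\pi]$.
\end{prop}

{\bf Proof:}

Let $A_i \supset \C G_i$ be algebras as in Lemma \ref{lemmakill}, and let $N = A_1 * A_2$ be their free product. As an $A_1$-bimodule,
$$N = A_1 \oplus (A_1 \otimes W \otimes A_1),$$
where $W$ is spanned by the reduced words which begin and end in $A_2$. For $p < n$, Poincar\'e duality gives $H^p(G_1 ; A_1 \otimes W \otimes A_1) = \Tor_{n-p}^{\C G_1}(A_1 , A_1) \otimes W = 0$. Hence $H^p(G_1 ; N) = H^p(G_1 ; A_1)$ for $p < n$, and likewise for $G_2$.

We construct $b \in \Omega(N)_{\Lambda_+}$ order by order, starting with $A_i = \C G_i$ and $b = 0$. Suppose that its curvature is $T^\nu \theta + \cdots$ with $\nu < \lambda$. By Proposition \ref{propr} and (\ref{eqMV}), the class of $\theta$ comes from the groups $H^p(G_i ; A_i)$ with $2 \leq p < n$. We enlarge $A_1$ and $A_2$ so that it vanishes, and correct $b$. After finitely many steps we reach the order $\lambda$, where $\theta^\Sigma = r$. By (\ref{eqMV}), $r$ belongs to $[G_1 , N]$ and to $[G_2 , N]$.

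The subalgebra $\C\pi$ has a compatible decomposition $\C G_1 \oplus (\C G_1 \otimes W_0 \otimes \C G_1)$, with $W_0 \subset W$. The map $p \otimes w \otimes q \mapsto qp \otimes w$ from $A_1 \otimes W \otimes A_1$ to $A_1 \otimes W$ kills commutators with $G_1$, and its kernel on $\C G_1 \otimes W_0 \otimes \C G_1$ consists of such commutators. It follows that $r \in f_1 + [G_1 , \C\pi]$ for some $f_1 \in \C G_1$. Likewise, $r \in f_2 + [G_2 , \C\pi]$ for some $f_2 \in \C G_2$.

We may take $f_1$ and $f_2$ supported on elements of area $\lambda$, hence on non-trivial elements. They have the same image in the space spanned by the conjugacy classes of $\pi$. But a non-trivial element of $G_1$ is conjugate neither to an element of $G_2$ nor to another element of $G_1$. Thus $f_1 = 0$. $\square$

\subsection{Removing the obstruction}

Let $(N , \rho)$ be such that $\rho(r) = 0$. A class $v \in H^1(L ; N) = H^1(\pi ; N)$ defines a lift $\rho_v$ of $\rho$ to $N[\epsilon]$, where $\epsilon^2 = 0$, which is unique up to conjugation.

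\begin{defi}
The Hessian of $(N , \rho)$ is the linear map $\Hs : H^1(L ; N) \to N$ defined by $\rho_v(r) = \epsilon \Hs(v)$.
\end{defi}

\begin{lemma}
\label{lemmalinear}
Let $(N , \rho)$ be regular with $\rho(r) = 0$, and let $u \in H^1(L ; N)_{\Lambda_+}$. Then $\overline{m}_0^u$ has order greater than $\lambda$, and the component $H^1 \to H^{n-1} = N$ of $\overline{m}_1^u$ equals $\pm T^\lambda \Hs + \cdots$.
\end{lemma}

{\bf Proof:}

The first assertion follows from Proposition \ref{propr} and regularity. Let $b$ correspond to $u$, and let us work modulo $T^{\lambda'}$, where $\lambda' > \lambda$ is at most the order of the curvature. Then $m_1^b$ is a differential.

There is an even cocycle $e = 1 + \cdots$. Indeed, if $m_1^b e = T^\nu w + \cdots$, the Leibniz rule shows that $e' = 2e - m_2^b(e,e)$ satisfies $e' = 1 + \cdots$ and that the coefficient of $T^\nu$ in $m_1^b e'$ is exact. We remove it and iterate.

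Let $v \in H^1(L ; N)$. Lift $b$ to an element $b_v$ with coefficients in $(N[\epsilon] , \rho_v)$. Its curvature is a multiple of $\epsilon$. By Proposition \ref{propr} and regularity, we can correct $b_v$ by multiples of $\epsilon$ until this curvature is $T^\lambda \theta + \cdots$, and then $\theta^\Sigma = \epsilon \Hs(v)$.

Consider the $2 \times 2$ matrices over $N[\epsilon]$, with the representation $\rho_v \oplus \rho$ and the element $b_v \oplus b$. Let $C$ be the space of forms with values in the upper right block. Reduction modulo $\epsilon$ gives an exact sequence
$$0 \to \epsilon \, \Omega(N) \to C \to \Omega(N) \to 0,$$
compatible with $m_1$, which equals $m_1^b$ at both ends. At order zero, its connecting map sends $1$ to $\pm v$. Lift $e$ to $\tilde{e} \in C_{\Lambda_0}$. Then $m_1 \tilde{e} = \epsilon \tilde{v}$, where $\tilde{v}$ reduces at order zero to a representative of $\pm v$. By (\ref{eqsquare}), $\epsilon \, m_1^b \tilde{v} = \pm T^\lambda m_2(\theta , 1) + \cdots$.

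We transport $\tilde{v}$ to the minimal model. Thus every $v \in H^1(L ; N)$ is the reduction of an element whose image by $\overline{m}_1^u$ is $T^\lambda w + \cdots$, with $w^\Sigma = \pm \Hs(v)$. So no coefficient of $\overline{m}_1^u$ on $H^1$ of order less than $\lambda$ can be the first non-zero one, and the coefficient of order $\lambda$ is as stated. $\square$

\begin{prop}
\label{prophensel}
Let $(N , \rho)$ be regular, with $\rho(r) = 0$ and surjective Hessian. Then there exists $u \in H^1(L ; N)_{\Lambda_+}$ such that $\overline{m}_0^u$ lies in $H^0(L ; N)_{\Lambda_+}$.
\end{prop}

{\bf Proof:}

The component of $\overline{m}_0^u$ in $H^{n-1}$ is a series $\kappa(u) = \sum_{j , \nu} T^\nu \kappa_{j,\nu}(u)$, where $\kappa_{j,\nu}$ is a homogeneous polynomial map of degree $j$ and $\nu$ runs over a closed discrete subset of $\R_+$. Apply Lemma \ref{lemmalinear} to $u = T^\tau u_0$, for $u_0 \in H^1(L ; N)$ and generic $\tau > 0$ tending to zero. We get $\kappa_{j,\nu} = 0$ for $\nu < \lambda$. The same lemma applied to $u = 0$ gives $\kappa_{0,\lambda} = 0$ and $\kappa_{1,\lambda} = \pm \Hs$.

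Hence, for some $\delta > 0$, $T^{-\lambda} \kappa(u)$ is the sum of $\pm \Hs(u)$, of terms of degree at least two in $u$, and of terms divisible by $T^\delta$. Using a linear right inverse of $\Hs$, the equation $\kappa(u) = 0$ is solved by successive approximations in $T^\delta H^1(L ; N)_{\Lambda_0}$. $\square$

\section{Representations and wreath products}

This part only uses that $r$ is non-zero, is homogeneous for rational homology and belongs to $[G_1 , \C\pi]$. Set $G = G_1 \times G_2$. The letters $a$ and $b$ now denote elements of $G_1$ and $G_2$.

\subsection{The lowest order term}

Let $\C G \langle X \rangle$ be the free product of $\C G$ with $\C[X]$. Its part of degree $j$ in $X$ has for basis the monomials $g_0 X g_1 \cdots X g_j$, with $g_i \in G$. The formulas
$$a \mapsto a, \qquad b \mapsto (1+X) \, b \, (1+X)^{-1}$$
define a morphism from $\C\pi$ to the completion of $\C G \langle X \rangle$. It is injective. Indeed, $\pi$ embeds in $G * \Z = F \rtimes G$, where $F$ is free on the conjugates by $G$ of the generator $1+X$ of $\Z$, and the Magnus expansion is injective on $\C F$, see \cite{Fox}.

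Write the image of $r$ as $\sum_{j \geq \ell} r_j(X)$, where $r_j$ has degree $j$ and $r_\ell \neq 0$. By Proposition \ref{propcommutator}, $r_\ell = \sum_a [a , P_a(X)]$ with $P_a$ of degree $\ell$. Since $G_1$ is central in $G$, we have $\ell \geq 1$. Set
$$\Gamma = \Big( \bigoplus_{\Z/\ell\Z} G_1 \times \bigoplus_{\Z} G_2 \Big) \rtimes \langle S \rangle,$$
where $S$ has infinite order and shifts the indices by one. We identify $G$ with the factors of index zero. Let $h \in \C\Gamma \otimes \C\Gamma^{op}$ be the derivative of $r_\ell$ at $S$. It is obtained by replacing, in all possible ways, one letter $X$ by the tensor sign and the other ones by $S$.

\begin{lemma}
\label{lemmawreath}
We have $r_\ell(S) = 0$ and $h \neq 0$.
\end{lemma}

{\bf Proof:}

Each $P_a(S)$ is a combination of elements $\gamma S^\ell$, with $\gamma$ in the base of the semidirect product. Both $\gamma$ and $S^\ell$ commute with $G_1$, so that $r_\ell(S) = 0$.

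The terms of $h$ whose second factor has degree zero in $S$ are obtained from $r_\ell$ by the map
$$g_0 X g_1 \cdots X g_\ell \longmapsto g_0 S g_1 \cdots S g_{\ell-1} \otimes g_\ell .$$
This map is injective, because the indices $0 , \dots , \ell - 1$ are distinct modulo $\ell$. $\square$

\subsection{Division rings}

\begin{defi}
\label{defadmissible}
A closed aspherical spin manifold $Y$ of dimension $n$ is called admissible if its fundamental group is virtually polycyclic, or if $n = 3$ and $Y$ is hyperbolic or has positive first Betti number.
\end{defi}

We assume that $Y$ is admissible. For a group $K$, let $\D(K)$ be the division closure of $\C K$ in the algebra of operators affiliated with its von Neumann algebra. We use the following facts, see \cite{Linnell} and Chapters 8 and 10 of \cite{Luck}.

A torsion-free group $K$ satisfies the strong Atiyah conjecture over $\C$ if and only if $\D(K)$ is a division ring. In this case $\D(K') \subset \D(K)$ for every subgroup $K'$, and $H_j(K ; \D(K))$ has dimension the $L^2$-Betti number $b_j^{(2)}(K)$. These groups are closed under directed unions. They are also closed under extensions $K \rtimes \Z$, and $\D(K \rtimes \Z)$ is the Ore field of fractions of the skew Laurent ring $\D(K)[s^{\pm 1}]$. They include the torsion-free virtually polycyclic groups, for which $\D(K)$ is the Ore field of fractions of $\C K$. They also include the locally indicable groups \cite{JL} and the torsion-free virtually cocompact special groups \cite{Schreve}, \cite{JZ}.

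Inversion in $K$ identifies $\D(K)^{op}$ with $\D(K)$, and twisting by a unitary character of $K$ defines an automorphism of $\D(K)$. Finally, $\D(K) \otimes \D(K') \to \D(K \times K')$ is injective. This is seen by clearing denominators, which reduces it to the same statement for von Neumann algebras. In particular, $\D(K) \cap \D(K') = \C$ inside $\D(K \times K')$.

Set $\E = \D(\Gamma)$ and $U = \E \otimes \E^{op}$.

\begin{lemma}
\label{lemmator}
The ring $\E$ is a division ring, $U$ is a domain and $\Tor_j^{\C G_i}(\E , \E) = 0$ for $j \geq 2$ and $i = 1,2$.
\end{lemma}

{\bf Proof:}

If $n = 3$ and $b_1(Y) > 0$, then $G_2$ is locally indicable \cite{Howie}. If $Y$ is hyperbolic, $G_2$ is virtually cocompact special \cite{Agol}. In all cases, the groups $\Z^p \times G_2^q$ thus belong to one of the three classes above. So $\D(\Gamma)$ and $\D(\Gamma \times \Gamma)$ are division rings, and the latter contains $U$.

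If $G_i$ is virtually polycyclic, $\E$ is flat over $\C G_i$ and we are done. Otherwise $n = 3$ and $i = 2$. The group $\Tor_j^{\C G_2}(\E , \E) = H_j(G_2 ; \E \otimes \E)$ is a quotient of the homology of any subgroup of finite index. By \cite{Agol}, we may thus assume that $G_2 = K \rtimes \Z$. The ring $A = \D(K)[s^{\pm 1}]$ is induced from $\D(K)$ as a $\C G_2$-module, and $\E$ is flat over $A$ on both sides. It is therefore enough to prove that $H_j(K ; \D(K) \otimes \D(K)) = 0$ for $j \geq 2$.

As the fundamental group of an open aspherical three-manifold, $K$ has a two-dimensional classifying space. Hence only $j = 2$ matters, and this homology group injects into $H_2(K ; \D(K \times K))$, where $K$ acts diagonally. Every finitely generated subgroup of $K$ is the fundamental group of a compact aspherical three-manifold with boundary, so that its second $L^2$-Betti number vanishes \cite{LL}. The last group is thus zero. $\square$\\

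A similar use of $b_2^{(2)} = 0$ is made in \cite{JLinton}. For $g \in G$, set $\delta_g = g \otimes g^{-1} - 1 \in U$. If $M$ and $M'$ are $\E$-vector spaces, $U$ acts on $\Hom(M' , M)$ by $(p \otimes q) v = p v q$.

\begin{lemma}
\label{lemmainjective}
Let $M$ and $M'$ be non-zero $\E$-vector spaces, $V = \Hom(M' , M)$ and $0 \neq k \in U$.

1) We have $kV = V$, and $H^p(G_i ; V) = 0$ for $p \geq 2$.

2) An element $\xi \in U$ kills the kernel of $k$ in $V$ if and only if $\xi \in Uk$.

3) Let $i \in \{ 1 , 2 \}$. If $\delta_g \xi \in Uk$ for all $g \in G_i$, then $\xi \in Uk$.
\end{lemma}

{\bf Proof:}

For every $U$-module $P$, $\Hom_U(P , V) = \Hom_\E(P \otimes_\E M' , M)$. This functor is exact and does not vanish on any $P \neq 0$. Applied to right multiplication by $k$ on the domain $U$, it gives $kV = V$. It also gives $H^p(G_i ; V) = \Hom_U(\Tor_p^{\C G_i}(\E , \E) , V)$, which proves 1). Applied to the submodule generated by $\xi$ in $U/Uk$, it gives 2).

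For 3), write $\delta_g \xi = \eta_g k$. As $U$ is a domain, $g \mapsto \eta_g$ is a cocycle. By Poincar\'e duality, $H^1(G_i ; U) = \Tor_{n-1}^{\C G_i}(\E , \E) = 0$. So $\eta_g = \delta_g \eta$ for some $\eta$, and $\delta_g (\xi - \eta k) = 0$. Hence $\xi = \eta k$. $\square$

\subsection{A pair of representations}

We first choose an $\E$-vector space $M$ and $X_1 \in \End M$ with $r_\ell(X_1) = 0$. If $\ell \geq 2$, we take $M = \E$ and $X_1 = S$. If $\ell = 1$, so that $r_1(X) = hX$, we take $M = \E \oplus U/Uh$ and $X_1(p , q) = (0 , 1 \otimes p)$. The annihilator of $X_1$ in $U$ is then exactly $Uh$. In both cases the derivative of $r_\ell$ at $X_1$ is $h$, which acts surjectively on $\End M$.

Fix a non-zero homomorphism $\psi : G_1 \to \Z$, extended by zero on $G_2$. Let $C$ bound $|\psi|$ on the terminal subwords of the words which appear in $r$, and fix an integer $m > 2C$. Let $t$ be a formal variable. Since $h$ is onto, we can solve order by order the equation
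$$r_\ell(X) + t^m r_{\ell+1}(X) + t^{2m} r_{\ell+2}(X) + \cdots = 0, \qquad X = X_1 + t^m X_2 + t^{2m} X_3 + \cdots .$$
Set $g = 1 + t^m X$. The representation
$$\rho : \pi \to (\End M)((t))^\times, \qquad \rho(a) = a, \quad \rho(b) = g b g^{-1},$$
then satisfies $\rho(r) = 0$.

Let $\chi$ be either the trivial character or $\chi_\mu$, and set $\rho' = t^\psi \chi \rho$. We extend $\psi$ and $\chi$ to $\Gamma$ by letting them be trivial on $S$ and the same on all copies of $G_i$. We denote by $M'$ the space $M$ with its $\E$-structure twisted by $\chi$, and regard $\rho'$ as acting on $M'((t))$. Set $V = \Hom(M' , M)$, so that $V((t))$ is a block of $\End(M \oplus M')((t))$.

\begin{prop}
\label{proppair}
The system $\big( \End(M \oplus M')((t)) , \rho \oplus \rho' \big)$ is regular and kills $r$. Moreover:

1) Its Hessian is onto on the two diagonal blocks and on the block $V((t))$.

2) We have $H^0(L ; V((t))) = 0$, and the kernel ${\cal K}$ of the Hessian on $H^1(L ; V((t)))$ is not zero.

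3) Let $c$ and $c'$ be elements of the diagonal blocks which commute with $\rho$ and $\rho'$, and are not both zero. If $cv = vc'$ for all $v \in {\cal K}$, then $c$ and $c'$ have the same leading term in $t$, and its coefficient is a scalar.
\end{prop}

{\bf Proof:}

Since $r$ is homogeneous, $\rho'(r) = 0$. After conjugation by $g$, the group $G_2$ acts on each block coefficient by coefficient, and so does $G_1$ on the diagonal blocks. Their cohomology vanishes in degrees $p \geq 2$ by Lemma \ref{lemmainjective}. If $\psi(a) \neq 0$, then $a - 1$ acts invertibly on the two other blocks, where all the cohomology of $G_1$ thus vanishes. This proves regularity and $H^0(L ; V((t))) = 0$.

For $v \in V((t))$, let $[v] \in H^1(L ; V((t)))$ be the class of the deformation which fixes $G_1$ and conjugates $G_2$ by $\left( \begin{smallmatrix} 1 & v \\ 0 & 1 \end{smallmatrix} \right)$. We have $c[v] = [cv]$ and $[v]c' = [vc']$. Since $G_1$ has no invariants, $[v] = 0$ if and only if $v \in g V^{G_2}((t)) g^{-1}$. The Hessian $\Hs[v]$ is the upper right entry of
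$$\sum_{j \geq \ell} r_j \begin{pmatrix} t^m X & vg \\ 0 & t^m X \end{pmatrix},$$
where $G_1$ acts on $M'$ with the additional factor $t^\psi$. This factor multiplies each term by a power of $t$ with exponent between $-C$ and $C$. Since $m > 2C$, the leading term comes from $r_\ell$, and
\begin{equation}
\label{eqhessian}
\Hs[v] = t^d \big( k v + O(t) v \big)
\end{equation}
for some $d \in \Z$. Here $O(t)$ is an operator which raises the order in $t$, and $k \neq 0$ is the sum of the terms $\gamma \otimes \gamma'$ of $h$ for which $\psi(\gamma')$ is minimal. As $kV = V$, the Hessian is onto, and every $v_0 \in \ker k$ is the constant term of a series $v$ with $\Hs[v] = 0$. On the first diagonal block, (\ref{eqhessian}) holds with $h$ in place of $k$. On the second one, the Hessian differs from this by an invertible scalar, by homogeneity of $r$. This proves 1).

Since $\Hs$ vanishes on the zero class, (\ref{eqhessian}) shows that $k$ kills $V^{G_2}$. This space contains the $\E$-linear maps, so that $1 \notin Uk$. By Lemma \ref{lemmainjective}, some $\delta_b$ does not belong to $Uk$, and
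$${\cal W} = \sum_{b \in G_2} \delta_b (\ker k) \neq 0.$$
In particular $\ker k$ is larger than $V^{G_2}$, which proves 2).

We turn to 3). Let $z , z' \in \End M$ be the coefficients of $c$ and $c'$ at the lowest power of $t$ which appears in one of them. They commute with $G$. The hypothesis gives $z v_0 - v_0 z' \in V^{G_2}$ for all $v_0 \in \ker k$. Hence
\begin{equation}
\label{eqW}
z w = w z' \quad \text{for all } w \in {\cal W}.
\end{equation}
The space ${\cal W}$ is stable under composition with the $\E$-linear endomorphisms of $M$ and $M'$. Being non-zero, its elements have images which cover $M$ and kernels which intersect trivially. By (\ref{eqW}), $z$ and $z'$ therefore commute with all $\E$-linear endomorphisms. They are thus given by elements of $\E$, which we denote by the same letters.

Set $\zeta = z \otimes 1 - 1 \otimes z' \in U$. It commutes with the $\delta_b$, so that $\delta_b \zeta$ kills $\ker k$ by (\ref{eqW}). Parts 2) and 3) of Lemma \ref{lemmainjective} give $\zeta \in Uk$. So $\zeta$ kills $V^{G_2}$, and $z \phi = \phi z'$ for every $\D(G_2)$-linear map $\phi : M' \to M$. Taking $\phi$ to be $\E$-linear, we get $z = z'$, and this element is not zero. Moreover $z \in \D(G_2)$, since otherwise we could choose $\phi$ with $\phi(p) = 0$ and $\phi(zp) \neq 0$ for some $p$.

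It remains to see that $z$ is a scalar. Since $c$ commutes with $[\rho(a) , \rho(b)] = t^m [a , [X_1 , b]] + \cdots$, the element $z$ commutes with $[a , [X_1 , b]]$ for all $a$ and $b$.

If $\ell \geq 2$, write $p^S = S p S^{-1}$. Then $[a , [S , b]] = (a - a^S)(b^S - b) S$. For $a , b \neq 1$, the first two factors are non-zero and commute with $z$. Hence $z = z^S$, which lies in $\D(G_2) \cap \D(G_2^S) = \C$.

If $\ell = 1$, the commutation says that $\delta_a \delta_b \zeta$ kills $X_1$, hence belongs to $Uh$. Applying twice part 3) of Lemma \ref{lemmainjective}, we get $\zeta \in Uh$. Now $h$ kills the endomorphisms which commute with $G_1$, because $r_1 = \sum_a [a , P_a]$ and $G_1$ is central in $G$. So does $\zeta$, and $z \in \D(G_1)$ as above. Hence $z \in \D(G_1) \cap \D(G_2) = \C$. $\square$

\section{Lagrangian connected sums}

We now combine the two previous parts. Admissible manifolds are those of Definition \ref{defadmissible}, and every orientable three-manifold is spin.

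\begin{theo}
\label{theomain}
Let $n \geq 3$ be odd, $Y$ be an admissible $n$-manifold and $Z$ be a spin rational homology $n$-sphere. Then $T^n \# Y \# Z$ has no Lagrangian embedding in $\C^n$.
\end{theo}

{\bf Proof:}

Assume that there is one. Let $r$ be given by Proposition \ref{propr}, and let $\rho$ and $\rho'$ be given by Proposition \ref{proppair}, with $\chi$ trivial. Proposition \ref{prophensel}, applied to each diagonal block, provides elements $u$ and $u'$ whose curvatures $c$ and $c'$ in the minimal model have degree zero. The coefficients of the series $c$ and $c'$ thus commute with $\rho$ and $\rho'$ respectively.

Consider the operator $\overline{m}_1$ deformed by $u \oplus u'$ on the block $V((t))$. The cohomology of this block lies in degrees $1$ and $n-1$, so that $\overline{m}_1$ has two components
$$\partial_+ : H^1_{\Lambda_0} \to H^{n-1}_{\Lambda_0}, \qquad \partial_- : H^{n-1}_{\Lambda_0} \to H^1_{\Lambda_0}.$$
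By Lemma \ref{lemmalinear}, $\partial_+ = \pm T^\lambda \Hs + \cdots$. Since $\Hs$ is onto, $\partial_+$ is onto once $T$ is inverted, and every $v \in {\cal K}$ is the constant term of some $\tilde{v}$ with $\partial_+ \tilde{v} = 0$. Relation (\ref{eqsquare}) then gives
$$\overline{m}_2^{\, u \oplus u'} (c , \tilde{v}) = \overline{m}_2^{\, u \oplus u'} (\tilde{v} , c').$$

Suppose that $c$ and $c'$ are not both zero, and let $c_\nu$ and $c'_\nu$ be their coefficients at the lowest power of $T$ which appears in one of them. We get $c_\nu v = v c'_\nu$ for all $v \in {\cal K}$. By Proposition \ref{proppair}, $c_\nu$ and $c'_\nu$ have the same non-zero leading term in $t$, with scalar coefficient. Now replace $\rho'$ by $\chi_\mu \rho'$. By $F_3$, the curvature of $u'$ becomes $-c'$. Proposition \ref{proppair} applies again, with $\chi = \chi_\mu$, and shows that $c_\nu$ and $-c'_\nu$ have the same leading term. This is absurd.

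Hence $c = c' = 0$. Then $\partial_- \partial_+ = 0$, so that $\partial_- = 0$. The cohomology of our block over $\Lambda$ is therefore the kernel of $\partial_+$, which is not zero because ${\cal K} \neq 0$. By \S \ref{subsectminimal}, $u \oplus u'$ corresponds to an element without curvature whose complex is not acyclic. This contradicts Proposition \ref{propdisplacement}. $\square$

\begin{cor}
Let $Y$ be a closed orientable prime three-manifold which is hyperbolic or has positive first Betti number. Then $T^3 \# Y$ has a Lagrangian embedding in $\C^3$ if and only if $Y = S^1 \times S^2$.
\end{cor}

{\bf Proof:}

Such a manifold is either $S^1 \times S^2$ or aspherical. The embedding is given by \cite{EEMS} in the first case and excluded by Theorem \ref{theomain} in the second one. $\square$

\begin{cor}
For no $n \geq 2$ does $T^n \# T^n$ have a Lagrangian embedding in $\C^n$.
\end{cor}

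{\bf Proof:}

For odd $n$, this is Theorem \ref{theomain}. For even $n$, the Euler characteristic is not zero. $\square$

\begin{rem}
1) The manifold $T^3 \# T^3$ is doubly covered by $T^3 \# T^3 \# (S^1 \times S^2)$, which does have a Lagrangian embedding in $\C^3$ by \cite{EEMS}. The obstruction of Theorem \ref{theomain} thus disappears on finite covers.

2) Our solution of $r = 0$ is a perturbation of a representation in which $G_1$ and $G_2$ commute. When both groups are non-abelian, the image of $r$ in $\C[G_1 \times G_2]$ has no reason to vanish, and another starting point is needed. With three aspherical summands or more, $r = 0$ is replaced by a system of equations. We leave both cases open.
\end{rem}

\addcontentsline{toc}{part}{Bibliography}

\end{document}
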